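# PV₁ cannot prove NP ⊄ coNP/poly

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that NP ⊆ coNP/poly is consistent with Cook's theory PV₁, even after adding every true $\forall\Sigma^b_1$ sentence. Earlier unconditional unprovability results for co-nondeterministic circuit lower bounds either concerned subexponential average-case bounds or held only in intuitionistic logic. We also show that Jeřábek's theory APC₁ cannot prove almost-everywhere, worst-case, superpolynomial lower bounds of this kind. Finally, we extend the Pich–Santhanam average-case unprovability theorem to $S^1_2+\mathrm{dWPHP}$, which contains both $S^1_2$ and APC₁. The main proof uses anticheckers to show that a true lower bound obstructs its own proof.

## 1. Introduction

### 1.1 Previous results

Can polynomial-time reasoning prove NP ⊄ coNP/poly? The best unconditional results towards a negative answer were the following.

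* Pich and Santhanam [PS21], building on Krajíček [Kra11], showed that PV₁ cannot prove that an NP language is hard *on average* for co-nondeterministic circuits of *subexponential* size. They also treated a fragment of APC₁, and left APC₁ itself open.
* Li and Oliveira [LO23] extended this to higher levels of the polynomial hierarchy. Their bounds are also subexponential and average-case, and they reach APC₁ only at the third level.
* Chen, Li and Oliveira [CLO25] treated worst-case polynomial bounds, but only for the *intuitionistic* theory $IS^1_2$. They name the average-case and subexponential restrictions as two of the three obstacles to reaching the major open problems of complexity theory.
* Ježil and Tsintsilidas [JT26] extended [PS21] to $\mathrm{PV}_1+\mathrm{LLIND}(s\Sigma^b_1)$, a subtheory of $S^1_2$, as a step towards Open Problem 5.8(d) of [Oli25].

Krajíček and Pudlák [KP90] proved a related result for the single proof system Extended Frege, with a size bound that is not a length in their model. See [KPS26] for a recent account that includes conditional results.

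We remove both restrictions in classical logic.

### 1.2 Formalization

For background see [Kra95]. We identify numbers with strings, and $\Sigma^b_i$ formulas are strict. As usual, $n\in\mathrm{Log}$ means $n=|a|$ for some $a$, and $n\in\mathrm{LogLog}$ means $n=||a||$.

Following [LO23], $T^j_{PV}$ is the set of true $\forall\Sigma^b_{j-1}$ sentences in the language of PV. Thus $T^1_{PV}\supseteq \mathrm{PV}_1$ is the true universal theory, and $T^2_{PV}$ asserts the totality of every TFNP problem. The scheme dWPHP says, for each PV-function $f$,

$$a>0\ \to\ \exists v<a(|b|+1)\ \forall u<a|b|\ \ f(u,c)\ne v .$$

APC₁ is $\mathrm{PV}_1+\mathrm{dWPHP}$.

A *verifier* is a PV-predicate $V(x,y)$ that includes a polynomial bound on $|y|$. It defines $L_V=\{x:\exists y\,V(x,y)\}$. The predicate $\mathrm{Acc}(D,x,w)$ says that the nondeterministic circuit $D$ accepts $x$ with witness $w$. Circuit size counts inputs, gates and wires.

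Let $\mathrm{Corr}_V(D,n)$ say that $D$ is a nondeterministic circuit on $n$ inputs that accepts exactly the complement of $L_V$:

* **completeness:** $\forall x\in\{0,1\}^n\ \exists v\ \big(V(x,v)\lor \mathrm{Acc}(D,x,v)\big)$;
* **soundness:** $\forall x\in\{0,1\}^n\ \forall y,w\ \neg\big(V(x,y)\land \mathrm{Acc}(D,x,w)\big)$.

The upper bound $L_V\in\mathrm{coNSIZE}[O(n^k)]$ is the sentence

$$\mathrm{UB}_k(V):\quad \exists c\in\mathrm{Log}\ \ \forall n\in\mathrm{Log}\setminus\{0\}\ \ \exists D\ \big(\mathrm{size}(D)\le cn^k\land \mathrm{Corr}_V(D,n)\big).$$

So NP ⊄ coNP/poly is the scheme $\{\neg\mathrm{UB}_k(\mathrm{SAT}):k\in\mathbb N\}$.

The almost-everywhere lower bound, as in [CLO25], is

$$\mathrm{LB}(V,s,n_0):\quad \forall n\in \mathrm{Log}\ \forall D\ \big(n\ge n_0\land\mathrm{size}(D)\le s(n)\to\neg\mathrm{Corr}_V(D,n)\big).$$

$\mathrm{LB}^{\exp}$ is the same sentence with $n\in\mathrm{LogLog}$.

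Finally, $\mathrm{LB}^{\rm avg}(V,\delta,c,n_0)$ says the following. For every $n\ge n_0$ in LogLog and every $D$ of size at most $2^{n^\delta}$, there is a list of at least $2^n/n^c$ distinct inputs at each of which completeness or soundness fails.

Throughout, $\delta\in(0,1)$ is rational.

### 1.3 Results

All three theorems are unconditional.

**Theorem A.** For every verifier $V$ there is $k\in\mathbb N$ such that $T^2_{PV}+\mathrm{UB}_k(V)$ is consistent. In particular, PV₁ does not prove NP ⊄ coNP/poly.

The exponent $k$ is standard, and the upper bound holds at every length of the model. So even the infinitely-often lower bound is unprovable. If NP ⊄ coNP/poly is true, then $k=2$ works for every $V$.

**Corollary A′.** Let $i\ge1$ and let $\pi(x)$ be $\Pi^b_{i+1}$. There are $k\in\mathbb N$ and a $\Sigma^b_{i+1}$ formula $\alpha$ such that $T^{i+2}_{PV}$ is consistent with

$$\exists c\in\mathrm{Log}\ \forall n\in\mathrm{Log}\setminus\{0\}\ \exists d\ \big(|d|\le cn^k\land\forall x\in\{0,1\}^n\,(\pi(x)\leftrightarrow\alpha(d,x))\big).$$

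Since $T^i_2\subseteq T^{i+2}_{PV}$, no level of Buss's hierarchy proves that the nonuniform polynomial hierarchy is infinite.

**Theorem B.** Let $T=T^1_{PV}+\mathrm{dWPHP}$, which contains APC₁. For every verifier $V$:

1. there is $k$ such that $T\nvdash\mathrm{LB}(V,n^k,n_0)$ for all $n_0$;
2. $T\nvdash\mathrm{LB}^{\exp}(V,2^{n^\delta},n_0)$ for all $\delta,n_0$.

**Theorem C.** For all $V,\delta,c,n_0$,

$$S^1_2+T^1_{PV}+\mathrm{dWPHP}\ \nvdash\ \mathrm{LB}^{\rm avg}(V,\delta,c,n_0).$$

### 1.4 The idea

Pich and Santhanam [PS23] show that a circuit upper bound can be *self-provable*. In the nonuniform version of their argument, they distinguish whether SAT is easy or hard, and supply either a circuit or the anticheckers of Lipton and Young [LY94] as advice.

We use the same case distinction and the same kind of advice in the opposite direction. If NP ⊆ coNP/poly, the standard model proves Theorem A. Otherwise there are anticheckers for unsatisfiability. From them we build a circuit that accepts nothing. We then make it accept any string that a purported proof asks about, by replacing some anticheckers with satisfiable instances while preserving the questions asked so far.

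Several other ideas are borrowed:

* The layout of the circuit is that of Lamport's one-time signatures [Lam79].
* Fixing a popular short message is the method of Fortnow and Santhanam [FS11].
* Hiding an algorithm's answers inside its own input recalls Ilango, Li and Williams [ILW23], who use obfuscation. We need no cryptographic assumption.
* Theorem B uses a recursion on input lengths like that of [CLO25].
* Theorem C uses Nisan–Wigderson designs [NW94], as in [Kra11, PS21], and an amplification argument in the style of Yao [Yao82].

## 2. Tools

We use two published results.

**Fact 1** (Goldwasser–Sipser [GS86], with the verifier's coins fixed as advice). There is an NP/poly predicate $\mathrm{GS}(C,1^e)$ with the following property. If the nondeterministic circuit $C$ accepts a fraction $\rho$ of its inputs, then

$$\rho\ge 2\cdot2^{-e}\ \Longrightarrow\ \mathrm{GS}(C,1^e)\ \Longrightarrow\ \rho\ge2^{-e}.$$

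This holds relative to every oracle.

**Fact 2** (Wilkie's witnessing theorem; see [Kra95, Tha02, Jeř04]). If $\varphi$ is open and $S^1_2+\mathrm{dWPHP}\vdash\forall u\exists v\,\varphi(u,v)$, then a probabilistic polynomial-time algorithm, given $u$, finds such a $v$ with probability at least $2/3$.

Fact 2 remains true after adding $T^1_{PV}$. A proof uses finitely many true universal axioms, with conjunction $\forall e\,\chi(e)$. Apply Fact 2 to $\forall u\,\exists v,e\,(\varphi(u,v)\lor\neg\chi(e))$.

We also need a form of Herbrand's theorem, close to that of [KPT91]. Let $\Gamma$ be a set of sentences $\forall\bar u\exists v\,\varphi(\bar u,v)$ with $\varphi$ universal, in a language with a constant. Universal sentences are included by taking $v$ to be a dummy variable. A *script* for $\Gamma$ is a formula

$$\bigwedge_{r=1}^q\varphi_r\big(\bar t_r(v_1,\dots,v_{r-1}),\,v_r\big),$$

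where each $\forall\bar u\exists v\,\varphi_r$ belongs to $\Gamma$ and each $\bar t_r$ is a tuple of terms.

**Lemma 1.** If every script for $\Gamma$ is satisfiable in some structure, then $\Gamma$ is consistent.

*Proof.* Add constants in $\omega$ stages. For every axiom and every tuple $\bar t$ of closed terms, add a fresh constant $c$ and the sentence $\varphi(\bar t,c)$.

Take finitely many of these sentences. Add, recursively, the sentences that introduce the new constants they mention, and order the result by stage. This is a script with constants in place of variables, so it is satisfiable.

By compactness all the new sentences have a common model. The values of closed terms form a substructure. The new sentences are universal, so they hold in this substructure, which is therefore a model of $\Gamma$. ∎

In scripts we read "$\forall x\in\{0,1\}^n$" as an unrestricted quantifier followed by truncation or padding to exactly $n$ bits.

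## 3. Anticheckers and a programmable circuit

An *instance* is an $m$-bit string encoding a Boolean circuit of size $O(m)$ with at most $m$ inputs. Malformed strings count as unsatisfiable, and instances can be padded to greater lengths.

A *certifier* is a nondeterministic circuit on $m$ inputs that accepts only unsatisfiable instances. Let $\sigma(m)$ be the least size of a certifier that accepts all of them.

**Lemma 2 (anticheckers).** There is a polynomial $p_1$ such that the following holds for all large $m$. If $S\ge m$ and $\sigma(m)>p_1(S)$, then there is a list $U$ of unsatisfiable instances such that every certifier of size at most $S$ accepts at most $3/4$ of the entries of $U$. The length of $U$ is a power of two between $S^2$ and $2S^2$.

*Proof.* Suppose that for every nonempty set $W$ of unsatisfiable instances, some certifier of size at most $S$ accepts at least half of $W$. Choosing greedily, at most $m+1$ certifiers cover all unsatisfiable instances. Their disjunction has size at most $p_1(S)$, a contradiction.

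So there is a nonempty $W$ of which every such certifier accepts less than half. Draw the entries of $U$ independently and uniformly from $W$. By Hoeffding's inequality, a fixed certifier accepts more than $3/4$ of them with probability at most $e^{-S^2/8}$. There are only $2^{O(S\log S)}$ circuits of size at most $S$, so some choice of $U$ works. ∎

A *group* is a $g$-tuple of instances. It is *live* if at least one entry is satisfiable. A *random group* has independent entries drawn uniformly from $U$, so it is never live.

**Lemma 3 (switching).** There is a polynomial $p_2$ with the following property. Let $U,S$ be as in Lemma 2. Let $C$ be a nondeterministic circuit whose input consists of $t$ groups, with $p_2(\mathrm{size}(C))\le S$. For $0\le j\le t$ put

$$\rho_j=\Pr_{\text{random }Z_{j+1},\dots,Z_t}\big[\exists\text{ live }Z_1,\dots,Z_j:\ C\text{ accepts }(Z_1,\dots,Z_t)\big].$$

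Then $\rho_j\ge\rho_0-j(3/4)^g$.

*Proof.* Let $j\ge 1$ and fix $Z_{j+1},\dots,Z_t$. Let $G$ be the set of all groups $Z_j$ for which some live $Z_1,\dots,Z_{j-1}$ make $C$ accept.

If $G$ contains a live group, then the event defining $\rho_j$ holds.

Otherwise, each of the $g$ coordinate projections of $G$ consists of unsatisfiable instances. Each projection is recognized by a nondeterministic circuit of size at most $p_2(\mathrm{size}(C))$. This circuit guesses the rest of $Z_j$, the groups $Z_1,\dots,Z_{j-1}$, assignments showing that those groups are live, and a witness for $C$. It is a certifier, so each projection contains at most $3/4$ of the entries of $U$. Hence a random group lies in $G$ with probability at most $(3/4)^g$.

Averaging over $Z_{j+1},\dots,Z_t$ gives $\rho_{j-1}\le\rho_j+(3/4)^g$. ∎

**The circuit.** Let $I=[q]\times[n]\times\{0,1\}$. A *key* is a family $Z=(Z_\iota)_{\iota\in I}$ of groups. Define a nondeterministic circuit $D_Z$ on $n$ inputs by

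$$D_Z\text{ accepts }x\iff \exists r\in[q]\ \forall p\in[n]:\ Z_{r,p,x[p]}\text{ is live}.$$

Here $x[p]$ is the $p$-th bit of $x$, and we call $r$ a *slot*. A witness has one $m$-bit field for each instance in the key. It is accepted if, for some $r$ and every $p$, some instance in $Z_{r,p,x[p]}$ is satisfied by its field. The circuit has size $O(qngm)$ and is computable from $Z$ in polynomial time.

## 4. Proof of Theorem A

If NP ⊆ coNP/poly, then $\mathbb N\models \mathrm{UB}_k(V)$ for some $k$, and we are done. So assume NP ⊄ coNP/poly. Then there is an infinite set $H\subseteq\mathbb N$ along which $\sigma(m)$ eventually exceeds every polynomial.

### 4.1 The theories

Let $\mathcal L^*$ extend the language of PV by a symbol for every function in FP/poly. Let $T^*\supseteq T^2_{PV}$ be the set of all true $\forall\Sigma^b_1$ sentences of $\mathcal L^*$. The $\Sigma^b_1$ formulas of $\mathcal L^*$ define exactly the NP/poly predicates.

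Add a constant $1^m$. Let $\Gamma_0$ consist of $T^*$, the axiom $m\in H$, and the axioms $m>j$ for all $j\in\mathbb N$. The formula $m\in H$ is open, because $m$ is given in unary. By compactness $\Gamma_0$ is consistent.

A universally quantified implication between $\Sigma^b_1$ formulas is equivalent to a $\forall\Sigma^b_1$ sentence. This gives the following principle.

> **Transfer.** Let $P,Q$ be $\Sigma^b_1$ formulas of $\mathcal L^*$. If $\forall\bar u\,(P(1^m,\bar u)\to Q(1^m,\bar u))$ is true for all large $m\in H$, then it holds in every model of $\Gamma_0$.

Define a padded verifier by $V'(x10^j,y)=V(x,y)$, with $V'$ false on all-zero strings. For $i\ge1$, obtain $\Gamma_i$ from $\Gamma_{i-1}$ by adding a constant $D_i$ and the axioms

$$\mathrm{Corr}_{V'}(D_i,m^i),\qquad \mathrm{size}(D_i)\le m^{2i+3}.$$

**Lemma 4.** If $\Gamma_{i-1}$ is consistent, then so is $\Gamma_i$.

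### 4.2 Proof of Lemma 4

Let $K\models\Gamma_{i-1}$. Write $n=m^i$, $D=D_i$ and $a=(1^m,D_1,\dots,D_{i-1})$. The axioms of $\Gamma_i$ are of three kinds:

* (a) sentences of $T^*$;
* (b) the completeness axioms for $D_1,\dots,D_i$;
* (c) universal sentences about the constants: the conditions on $m$, well-formedness, the size bounds, and soundness.

By Lemma 1 it suffices to satisfy an arbitrary script. We do so in $K$, keeping the old constants and choosing a value of $D$ for which all axioms (c) hold in $K$. We may therefore drop the conjuncts of kind (c) and set their dummy variables to 0.

After inserting extra conjuncts, we may assume that the script has $q$ rounds. Round $r$ consists of a conjunct of kind (a),

$$\varphi_r(a,D,u_{\le r},v_{<r}),$$

followed by a conjunct of kind (b),

$$V'(x_r,v_r)\lor\mathrm{Acc}(D_{j_r},x_r,v_r),\qquad\text{where } x_r=t_r(a,D,u_{\le r},v_{<r}).$$

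Here $j_r\le i$, and the term $t_r$ always evaluates to a string of length $m^{j_r}\le n$. In $\mathbb N$, for all values of the other arguments, some $u_r$ of polynomial length satisfies $\varphi_r$.

The size bounds and witness bounds give each of $a,D,u_r,v_r$ a length bound polynomial in $m$. These polynomials depend on the script. All objects below range within these bounds.

**Step 1: counting in $\mathbb N$.** Let $m\in H$ be large. Use keys with parameters $q$, $n$ and $g=mn$. Then $\mathrm{size}(D_Z)=O(qm^2n^2)\le m^{2i+3}$.

A *history* of length $r\le q$ is a tuple

$$h=(a;\,x_1,o_1,\dots,x_r,o_r),$$

where $|x_s|=m^{j_s}$ and each $o_s$ is either a string or the symbol $*$. The symbol $*$ is permitted only when $j_s=i$. It means "make $D$ accept $x_s$". Put

$$J(h)=\{(s,p,x_s[p]) : o_s=*,\ p\in[n]\}\subseteq I .$$

A key $Z$ *follows* $h$ if its groups indexed by $J(h)$ are live and there are $u_1,v_1,\dots,u_r,v_r$ such that, with $D=D_Z$, for every $s\le r$:

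* $\varphi_s$ holds and $t_s$ evaluates to $x_s$;
* if $o_s$ is a string, then $v_s=o_s$;
* if $o_s=*$, then $\mathrm{Acc}(D_Z,x_s,v_s)$.

For $r<q$, the key *follows* $(h,x)$ if these values can be chosen together with a $u_{r+1}$ for which $\varphi_{r+1}$ holds and $t_{r+1}$ evaluates to $x$.

Choose independent random groups at the indices outside $J(h)$. Let $\rho(h)$ be the probability that they can be completed to a key that follows $h$. Define $\rho(h,x)$ in the same way.

We have not yet fixed $U$. The properties "can be completed to a key that follows $h$" and "can be completed to a key that follows $(h,x)$" do not mention $U$. They have nondeterministic circuits of size at most $m^b$, where $b$ depends only on $i$ and the script. Choose a polynomial $S(m)$ large enough for Lemma 3 to apply to such circuits. Let $U=U_m$ be given by Lemma 2. It exists for all large $m\in H$ and has polynomial length.

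Four facts follow.

1. $\rho(h)=1$ if $h$ has length 0.
2. If $h$ has length $r<q$, then $\rho(h,x)\ge2^{-n}\rho(h)$ for some $x$.
3. $\rho(h,x,o)\ge\rho(h,x)-n(3/4)^g$ for every permitted $o$.
4. If $\rho(h)>0$, then some key follows $h$ and uses only entries of $U$ outside $J(h)$.

Facts 1 and 4 of this list are immediate from the definitions.

For (2), a suitable $u_{r+1}$ always exists. So every key that follows $h$ follows $(h,x)$ for one of at most $2^n$ strings $x$.

For (3), if $o$ is a string then the two probabilities are equal. If $o=*$, apply Lemma 3 to the $n$ groups indexed by $(r+1,p,x[p])$, $p\in[n]$. These indices lie outside $J(h)$. A key that follows $(h,x)$ and has these groups live also follows $(h,x,*)$, because $D_Z$ then accepts $x$.

**Step 2: expressing the counting by $\Sigma^b_1$ formulas.** Call a history of length $r$ a *position* of depth $2r$, and call $(h,x)$ a position of depth $2r+1$. Put $\varepsilon_s=2^{-(s+1)(n+1)}$.

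With $U_m$ as advice, we can compute from a position $\xi$ a nondeterministic circuit that accepts a fraction $\rho(\xi)$ of its inputs. Its input bits select entries of $U_m$. The Goldwasser–Sipser predicate therefore gives a $\Sigma^b_1$ formula $\mathrm{Big}$ of $\mathcal L^*$ such that, for $\xi$ of depth $s$,

$$\rho(\xi)\ge2\varepsilon_s\ \Longrightarrow\ \mathrm{Big}(\xi)\ \Longrightarrow\ \rho(\xi)\ge\varepsilon_s .$$

We have $2\varepsilon_{s+1}=2^{-n}\varepsilon_s\le\varepsilon_s/2$. Since $q$ is fixed and $g=mn$, we also have $n(3/4)^g\le\varepsilon_{2q}/2$ for large $m$. So (1)–(4) give the following, for all large $m\in H$.

* (1′) $\mathrm{Big}(h)$ holds for $h$ of length 0.
* (2′) $\mathrm{Big}(h)\to\exists x\,\mathrm{Big}(h,x)$ for $h$ of length less than $q$.
* (3′) $\mathrm{Big}(h,x)\to\mathrm{Big}(h,x,o)$ for every permitted $o$.
* (4′) $\mathrm{Big}(h)\to\exists Z\,[Z$ follows $h$ and uses only entries of $U$ outside $J(h)]$.

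One more statement is true.

* (5′) If $Z$ uses only entries of $U$ outside $J(h)$, and $\mathrm{Acc}(D_Z,x,w)$, then $x=x_s$ for some $s$ with $o_s=*$.

Indeed, the entries of $U$ are unsatisfiable. So acceptance through slot $s$ requires $(s,p,x[p])\in J(h)$ for every $p$.

By Transfer, (1′)–(5′) hold in $K$. So do the well-formedness and the size bound of $D_Z$.

**Step 3: answering inside $K$.** Start with the history of length 0 given by the value of $a$ in $K$. It is Big by (1′). In round $r=1,\dots,q$, use (2′) to obtain $x_r\in K$, and choose $o_r$ as follows.

* If $j_r<i$, use the completeness of $D_{j_r}$ in $K$ to choose $o_r$ with $V'(x_r,o_r)\lor\mathrm{Acc}(D_{j_r},x_r,o_r)$.
* If $j_r=i$ and $K\models\exists y\,V'(x_r,y)$, let $o_r$ be such a $y$.
* Otherwise let $o_r=*$.

By (3′) the extended history is Big.

After $q$ rounds, (4′) gives a key $Z\in K$ and values $u_r,v_r\in K$ witnessing that $Z$ follows the final history. With $D=D_Z$, these values satisfy every conjunct of kinds (a) and (b).

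By (5′), every string accepted by $D_Z$ in $K$ is some $x_s$ with $o_s=*$. Such a string has no $V'$-witness in $K$. So $D_Z$ is sound in $K$, and all axioms (c) hold. This proves Lemma 4. ∎

### 4.3 The model

By Lemma 4 and compactness, $\bigcup_i\Gamma_i$ has a model $K$. Let

$$K'=\{b\in K: |b|\le m^j\text{ for some }j\in\mathbb N\}.$$

The set $K'$ is closed under the functions of $\mathcal L^*$ and contains every $D_i$. All existential quantifiers in our axioms are polynomially bounded, so $K'\models\bigcup_i\Gamma_i$.

Let $\ell\ge1$ be a length in $K'$. Then $m^{i-1}\le\ell<m^i$ for some standard $i\ge 1$. Fix the last $m^i-\ell$ inputs of $D_i$ to $10\cdots0$. The resulting circuit $D$ satisfies $\mathrm{Corr}_V(D,\ell)$ and has size at most $m^{2i+3}\le m^5\ell^2$.

Hence $K'\models T^2_{PV}+\mathrm{UB}_2(V)$, with $c=m^5$. This proves Theorem A. ∎

### 4.4 Proof of Corollary A′

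Let $A$ be $\Sigma^p_i$-complete. Sections 3 and 4.1–4.3 apply verbatim when all circuits, including instances, may have $A$-gates and $\mathcal L^*$ names all functions in $\mathrm{FP}^A/\mathrm{poly}$. The case distinction is now whether $\mathrm{NP}^A\subseteq\mathrm{coNP}^A/\mathrm{poly}$.

Write $\pi(x)$ as $\neg\exists y\,V(x,y)$ with $V\in\Pi^b_i$, so that $V$ is a $\mathrm P^A$ predicate. In either case we obtain a model of the relativized $T^*$ and the relativized $\mathrm{UB}_k(V)$.

Every $\Sigma^b_i$ or $\Pi^b_i$ formula of PV has its characteristic function and Skolem functions in $\mathrm{FP}^A$. By induction on the formula, the true universal sentences relating these functions prove it equivalent to an open $\mathcal L^*$-formula. So the model satisfies $T^{i+2}_{PV}$.

The predicate "the oracle circuit coded by $d$ accepts $x$" is in $\Sigma^p_{i+1}$. Let $\alpha(d,x)$ be a $\Sigma^b_{i+1}$ formula of PV defining it in $\mathbb N$. Both directions of this equivalence are true implications between $\Sigma^b_1$ formulas of $\mathcal L^*$, so they hold in the model. Enlarging $c$ and $k$ to pass from circuit size to code length finishes the proof. ∎

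## 5. Proof of Theorem B

Let $\tau(m)$ be the least size of a deterministic circuit that finds a satisfying assignment for every satisfiable $m$-bit instance. Let $\omega(n)$ be the least size of one that finds a $V$-witness for every $x\in L_V\cap\{0,1\}^n$. By the Cook–Levin theorem there is an integer $e\ge1$ such that, for large $n$,

$$\omega(n)\le\tau(n^e)+n^{O(1)}.\tag{5.1}$$

Here we use keys with $g=1$ whose instances are all *satisfiable*. The circuit $D_Z$ then accepts every string, but its witnesses are hard to find.

**Lemma 5.** Suppose $T=T^1_{PV}+\mathrm{dWPHP}$ proves $\mathrm{LB}(V,s,n_0)$ or $\mathrm{LB}^{\exp}(V,s,n_0)$. Put $N=n$ in the first case and $N=2^n$ in the second. There is a constant $d$ such that, for all large $n$ and all $m$ with $dnm\le s(n)$,

$$\tau(m)\le (Nm)^d\,(\omega(n)+1).$$

*Proof.* Add to $T$ a constant $D$ and a constant witnessing $n\in\mathrm{Log}$, or $n\in\mathrm{LogLog}$ in the second case. Add the axioms $n\ge n_0$, $\mathrm{size}(D)\le s(n)$ and $\mathrm{Corr}_V(D,n)$. This theory is inconsistent. By Lemma 1, some script, of length $q$ say, is unsatisfiable in every structure. In particular it is unsatisfiable in $\mathbb N$, whatever the values of the new constants.

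Fix $n$, $m$ and any nonempty set $W$ of satisfiable $m$-bit instances. Fix a satisfying assignment for each member of $W$. Draw the $2qn$ instances of a key $Z$ independently and uniformly from $W$, and put $D=D_Z$. The size axiom holds if $d$ is large enough.

Choose $v_1,\dots,v_q$ in order. All values will have length $(Nm)^{O(1)}$.

* For a dWPHP conjunct with $a>0$, let $v_r$ be a sufficiently long random number reduced modulo $a(|b|+1)$. Whatever happened earlier, the conjunct holds with probability at least $1/(2|b|+2)$.
* For a completeness conjunct about $x$, run the circuit of size $\omega(n)$. If it finds a $V$-witness, use it. Otherwise $x\notin L_V$, and we *sign* $x$. That is, we let $v_r$ contain the fixed assignments for the instances at the indices $(r,p,x[p])$, $p\in[n]$, and zeros elsewhere. Call these indices *opened*.
* In all other cases put $v_r=0$.

With probability at least $\gamma=(Nm)^{-O(1)}$, all dWPHP conjuncts hold. In that event a soundness conjunct must fail, since all other conjuncts are true. Its terms then evaluate to $x,y,w$ with $V(x,y)$ and $\mathrm{Acc}(D_Z,x,w)$.

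Since $x\in L_V$, it differs from every signed string. For some slot $r$, the witness $w$ satisfies the instances at all indices $(r,p,x[p])$. At most one string was signed in slot $r$, so one of these indices was not opened.

Hence there is a fixed index $\iota$ such that, with probability at least $\gamma'=\gamma/(2qn)$, the index $\iota$ is not opened and the process yields a satisfying assignment for $Z_\iota$. By averaging, fix the coins and the other instances, with their assignments, so as to preserve this probability.

Now treat $Z_\iota$ as the input, and abort if $\iota$ has to be opened. We obtain a deterministic circuit of size $q\,\omega(n)+(Nm)^{O(1)}$ that solves at least a $\gamma'$ fraction of $W$.

The set $W$ was arbitrary, and the bounds do not depend on it. Apply this repeatedly to the set of satisfiable instances not yet solved. Then $\lceil m/\gamma'\rceil$ circuits solve them all. Running these circuits and checking their outputs gives the claimed bound. ∎

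**Part 1.** If NP ⊆ P/poly, then $\mathrm{LB}(V,n^k,n_0)$ is false for a large enough $k$ and all $n_0$. It is then unprovable, because $T$ is sound.

Otherwise put $k=2e+2$, and suppose $T\vdash\mathrm{LB}(V,n^k,n_0)$. Lemma 5 with $m=n^{2e}$, together with (5.1), gives constants $d'$ and $n_*\ge2$ such that

$$\tau(n^{2e})+1\le n^{d'}\big(\tau(n^e)+1\big)\qquad\text{for all }n\ge n_* .$$

Put $\ell_j=n_*^{2^j}$. By induction on $j$,

$$\tau(\ell_j^e)+1\le\big(\tau(n_*^e)+1\big)\,\ell_j^{d'} .$$

Every large $m$ satisfies $m\le\ell_j^e\le m^2$ for some $j$. By padding, $\tau$ is polynomially bounded. So NP ⊆ P/poly, a contradiction.

**Part 2.** Suppose $T\vdash\mathrm{LB}^{\exp}(V,2^{n^\delta},n_0)$. Table lookup gives $\omega(n)\le2^{O(n)}$. So Lemma 5 gives $\tau(n^c)\le2^{O(n)}$ for every fixed $c$.

By padding and (5.1), $\omega(n)\le2^{O(n^{e/c})}$. For $c>e/\delta$ this makes the lower bound false, contradicting the soundness of $T$. ∎

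## 6. Proof of Theorem C

Suppose the theory proves $\mathrm{LB}^{\rm avg}(V,\delta,c,n_0)$. We draw one consequence from the truth of this sentence and one from its provability.

**Hardness.** Let $m$ be large, let $\mu$ be the density of $L_V$ in $\{0,1\}^m$, and put $\eta=m^{-c}$.

> (H) A deterministic circuit of size at most $2^{m^\delta}/2$ finds $V$-witnesses for at most a $\mu-\eta$ fraction of $\{0,1\}^m$.

To see this, consider the circuit that accepts when no witness is found. As a circuit for the complement of $L_V$, it errs exactly on the unsolved members of $L_V$.

**A forging algorithm.** A *table* for $D$ is a sequence $(v_x)_{x\in\{0,1\}^n}$ with $V(x,v_x)\lor\mathrm{Acc}(D,x,v_x)$ for every $x$. For $n\in\mathrm{LogLog}$ this is a polynomial-time condition, and it implies completeness.

So the theory proves the following. If $n\ge n_0$, $\mathrm{size}(D)\le2^{n^\delta}$ and $D$ has a table, then there are $x,y,w$ with $V(x,y)\land\mathrm{Acc}(D,x,w)$. By Wilkie's theorem, a randomized algorithm $F$, given $D$ and a table, finds such a triple with probability at least $2/3$ in time $2^{O(n)}$.

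**The circuit.** Let $n$ be large and let $m$ be the least power of two with $m^\delta\ge n^2$. With $\mu,\eta$ as above, put

$$t=\lceil4n/\eta^2\rceil,\qquad\theta=(\mu-\eta/2)\,t .$$

Both $m$ and $t$ are polynomial in $n$.

View $x\in\{0,1\}^n$ as the coefficient vector of a polynomial of degree less than $n$ over $\mathbb F_m$. Let $J_x\subseteq\mathbb F_m^2$ be its graph. Then $|J_x|=m$, and $|J_x\cap J_{x'}|<n$ for $x\ne x'$.

Choose independent uniform strings $s_1,\dots,s_t\in\{0,1\}^{\mathbb F_m^2}$. Let $D$ accept $x$ with witness $(y_1,\dots,y_t)$ if $V(s_j|_{J_x},y_j)$ holds for at least $\theta$ indices $j$. The size of $D$ is polynomial in $n$.

Let $y(z)$ be the least $V$-witness for $z$, or 0 if there is none. Define

$$v_x=\begin{cases}y(x)&\text{if }x\in L_V,\\ \big(y(s_1|_{J_x}),\dots,y(s_t|_{J_x})\big)&\text{otherwise.}\end{cases}$$

For each $x$, the strings $s_j|_{J_x}$ are independent and uniform. By Hoeffding's inequality, the probability that fewer than $\theta$ of them lie in $L_V$ is at most $e^{-t\eta^2/2}\le e^{-2n}$. So $(v_x)$ is a table with probability at least $1-2^ne^{-2n}$, and $F$ succeeds with overall probability at least $1/2$.

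**Extracting witnesses.** There is a fixed $x^*\in L_V\cap\{0,1\}^n$ for which $F$ outputs a $D$-witness with probability at least $\varepsilon=2^{-n-1}$. Fix the coins of $F$, and all bits of the $s_j$ outside $J_{x^*}$, so as to preserve this probability. The strings $z_j=s_j|_{J_{x^*}}$ remain independent and uniform.

For $x\in L_V$, including $x^*$, the entry $v_x$ is a constant. For any other $x$, the $j$-th component of $v_x$ depends on fewer than $n$ bits of $z_j$, so it can be computed by table lookup.

Thus there is a circuit $C$ of size $2^{O(n)}$ mapping $(z_1,\dots,z_t)$ to $(y_1,\dots,y_t)$ such that

$$\Pr\big[V(z_j,y_j)\text{ holds for at least }\theta\text{ indices }j\big]\ge\varepsilon.\tag{6.1}$$

Call $z\in\{0,1\}^m$ *easy* if, for some $j$,

$$\Pr[V(z_j,y_j)\mid z_j=z]\ge\varepsilon/(2t).$$

On input $z$, try every position $j$ with $\lceil2t(m+1)/\varepsilon\rceil$ random settings of the other inputs of $C$. An easy $z$ remains unsolved with probability less than $2^{-m}$. So some fixed choice of settings solves every easy $z$.

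The resulting circuit has size $2^{O(n)}\le2^{m^\delta}/2$. By (H), the easy strings have density at most $\mu-\eta$.

By Hoeffding's inequality, the probability that at least $\theta$ of the $z_j$ are easy is at most $e^{-2n}$. The probability that some $z_j$ that is not easy receives a valid witness is at most $t\cdot\varepsilon/(2t)=\varepsilon/2$.

So (6.1) gives $\varepsilon\le\varepsilon/2+e^{-2n}$, which is false for large $n$. ∎

## 7. Scope of the results

**The axioms in Theorem A.** The sentence $\mathrm{LB}(V,n^k,n_0)$ is $\forall\Sigma^b_2$. If it is true, it belongs to $T^3_{PV}$. So the theorem cannot be extended from $T^2_{PV}$ to $T^3_{PV}$ if the expected lower bounds for SAT hold.

**The constant in $\mathrm{UB}_k$.** In our model the constant $c$ is nonstandard. This is unavoidable for SAT if NP ⊄ coNP/poly, because each standard $c$ is refuted by a finite computation. The same $c$ serves all lengths, including $c^j$ for every standard $j$.

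**The average-case hypothesis in Theorem C.** Suppose every TFNP problem is solvable in polynomial time. Then $S^1_2+T^1_{PV}$ proves every true sentence $\mathrm{LB}^{\exp}(V,2^{n^\delta},n_0)$. Indeed, $S^1_2$ collects a table from completeness, and a true universal axiom says that some PV-function turns the table into a violation of soundness. A worst-case version of Theorem C would therefore derive the hardness of TFNP from a worst-case lower bound for NP.

**What remains open.** We do not settle whether APC₁ is consistent with $\mathrm{UB}_k(\mathrm{SAT})$ for some $k$, since Theorem B concerns almost-everywhere lower bounds. We also do not address lower bounds against deterministic circuits, the third obstacle named in [CLO25].
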